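\documentclass[11pt]{amsart}
\usepackage[centering,text={15.5cm,22cm}]{geometry}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\PP}{\mathbb P}
\newcommand{\fD}{\mathfrak D}
\newcommand{\fm}{\mathfrak m}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\sn}{\mathsf n}
\newcommand{\tC}{\widetilde C}
\newcommand{\Log}{\operatorname{Log}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\ev}{\mathrm{ev}}

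\begin{document}

\title[Scattering diagrams from holomorphic discs in any dimension]{Scattering diagrams from holomorphic discs in log Calabi--Yau varieties of any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We count holomorphic discs with boundaries on torus fibres in a log Calabi--Yau variety of arbitrary dimension with a toric model. The discs of Maslov index zero define a flat connection on the base of the fibration. We prove that its holonomy is the scattering diagram of Arg\"uz--Gross, so that it recovers the canonical wall structure of Gross--Siebert. The case of surfaces is due to Bardwell-Evans, Cheung, Hong and Lin. We also show that Maslov index two discs, counted relative to the boundary divisor, are enumerated by broken lines. No affineness or positivity is assumed. As an application, we obtain cluster scattering diagrams of every rank from holomorphic discs.
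\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A \emph{log Calabi--Yau pair with a toric model} is a pair $(X,D)$ in which $X$ is the blowup of a smooth projective toric variety $X_\Sigma$ along disjoint general smooth hypersurfaces $H_1,\dots,H_s$ of its toric divisors, and $D$ is the proper transform of the toric boundary. Gross--Siebert \cite{GS} build the mirror of $(X,D)$ from the \emph{canonical wall structure}, whose wall functions are generating series of punctured Gromov--Witten invariants. For surfaces this is the canonical scattering diagram of Gross--Hacking--Keel \cite{GHK}. Arg\"uz--Gross \cite{AG} computed it from a scattering diagram $\fD_{(X_\Sigma,H)}$ in a vector space $M_\R$, which generalizes that of Gross--Pandharipande--Siebert \cite{GPS}. In the SYZ picture, the algebraic curves in these constructions stand in for Maslov index zero discs in $X\setminus D$ with boundaries on torus fibres.

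For surfaces this picture was confirmed by Bardwell-Evans, Cheung, Hong and Lin \cite[Theorem 1.1]{BCHL}. They showed that the wall-crossing of the fibres $L_u$ pulled back from the toric model converges to the diagram of \cite{GPS} as the exceptional curves shrink. Their argument does not extend to higher dimensions. The fibres bounding Maslov index zero discs then fill open sets, and the proof of compactness of the disc moduli uses a property of curves in toric surfaces. Nor can one pass to stable discs in $X$, since Auroux \cite{A2} found that spheres in $D$ can make the wall-crossing inconsistent. The related work that we know of gives tropical formulas in complex dimension two \cite{VW} or for toric varieties \cite{N}, constructs Floer-theoretic mirrors without comparing their walls with the canonical ones \cite{T,Y,Gr}, or counts non-archimedean curves \cite{KY}.

Our approach is to write the moduli spaces down. A disc in $X\setminus D$ is a Blaschke product whose zeros satisfy explicit equations. We compactify the configuration space of the zeros so that these equations become a smooth section of a vector bundle over a manifold with corners. This gives a global Kuranishi chart, in which collisions of zeros have real codimension two. Averaging over deformations of the centres $H_i$, the boundaries of the Maslov index zero discs define a one-form $A$ on $M_\R$ with values in the derivations of $\R[M][[t_1,\dots,t_s]]$. It plays the role of the pseudo-isotopy in Fukaya's trick \cite{F,L}. Write $\fm=(t_1,\dots,t_s)$.

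\begin{theorem}[see Corollary \ref{flat} and Theorem \ref{main}]\label{intro1}
Let $(X,D)$ be a log Calabi--Yau pair with a toric model, of any dimension. The connection $d+A$ defined by the Maslov index zero discs is flat. For each $k$ there are finitely many rational linear hyperplanes in $M_\R$ and a constant $K$ such that, modulo $\fm^{k+1}$,
\begin{enumerate}
\item $A$ vanishes at all points at distance greater than $K$ from the hyperplanes;
\item parallel transport between two such points is the path-ordered product of $\fD_{(X_\Sigma,H)}$.
\end{enumerate}
In particular, the canonical wall structure of $(X,D)$ is recovered from holomorphic discs.
\end{theorem}

Comparing coefficients gives an equality between open and algebraic invariants.

\begin{corollary}[Corollary \ref{openclosed}]
The Maslov index zero open Gromov--Witten invariants attached to the scattered walls are weighted sums of punctured Gromov--Witten invariants of $(X,D)$.
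\end{corollary}

We next consider discs that meet $D$ once, with contact order $m$, and meet the $i$-th exceptional divisor $\beta_i$ times. When $m$ generates a ray of $\Sigma$, these have Maslov index two. Their count $\sn_{m,\beta}(x)$ through a point $x\in L_u$ is defined in the usual way, by perturbing the Kuranishi section. It involves no averaging and no deformation of $(X,D)$.

\begin{theorem}[see Theorem \ref{broken}]\label{intro2}
If $u$ is a general point as in Theorem \ref{intro1} and $|\beta|\le k$, then $\sn_{m,\beta}(x)$ is the weighted number of broken lines of class $\beta$ with asymptotic direction $m$ and endpoint $u$.
\end{theorem}

These numbers alone determine the wall-crossing (Remark \ref{faithful}). Finally, for surfaces and for cluster varieties the walls are thin, and there is no need to move far from them.

\begin{theorem}[see Theorem \ref{exact} and Corollary \ref{cluster}]\label{intro3}
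For a skew-symmetrizable seed of any rank with no isolated mutable index, the cluster scattering diagram of \cite{GHKK} and its theta functions are given by disc counts in the toric model of the Langlands dual $\mathcal X$-variety. The same holds for the diagram of \cite{GPS} and a toric model of a surface with generic centres, orbifold blowups included.
\end{theorem}

In \cite{BCHL} the cluster application is restricted to rank two, and Floer theory for orbifold blowups is treated only in a local model.

The statement one would like in the end is Theorem \ref{intro1} for every log Calabi--Yau pair with maximal boundary. We do not prove this, as our charts need a dense torus. Our counts are relative to $D$, so we do not compute the absolute potential of a non-Fano $X$. We also do not compare our charts with other Kuranishi structures. In the setting of \cite{BCHL}, the two constructions give the same diagram because both give that of \cite{GPS}.

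Several ideas are borrowed. The description by Blaschke products is due to Cho--Oh \cite{CO}, and torus-invariant perturbations to Fukaya--Oh--Ohta--Ono \cite{FOOO}. Flatness is proved by Kontsevich's argument with Stokes' theorem on configuration spaces \cite{K}, and it is an instance of the master equation proposed in \cite{A2}. Flat connections asymptotic to scattering diagrams, with theta functions as flat sections, were constructed on the complex side in \cite{CLM,LMY}. The nilpotent variables come from \cite{GPS}, and the characterization of a diagram by its incoming walls from \cite{KS}.

Section \ref{s2} fixes the geometric setting and recalls the theorem of Arg\"uz--Gross. Section \ref{s3} constructs the moduli spaces and proves a multiple cover formula, and Section \ref{s4} proves flatness. Theorems \ref{intro1} and \ref{intro2} are proved in Section \ref{s5}, and Theorem \ref{intro3} in Section \ref{s6}.

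\subsection*{Notation}
\begin{itemize}
\item $M$ is a lattice, $N$ is its dual, and $T=M\otimes\C^*$. We write $x^n$ ($n\in N$) for the characters of $T$, and $z^m$ ($m\in M$) for the monomials of $\R[M]$.
\item $\Log:T\to M_\R$ is given by $\langle n,\Log x\rangle=-\log|x^n|$, and $L_u=\Log^{-1}(u)$. The angle coordinate is $\alpha=\frac1{2\pi}\arg x\in M_\R/M$.
\item For $\beta\in\mathbb N^s$ we put $|\beta|=\sum\beta_i$, $\beta!=\prod\beta_i!$ and $t^\beta=\prod t_i^{\beta_i}$.
\end{itemize}

\section{Preliminaries}\label{s2}

\subsection{Toric models}
We work with the following \emph{blowup data}. For $i=1,\dots,s$ we are given $m_i\in M\setminus\{0\}$ and a Laurent polynomial $h_i$ whose set of exponents $P_i$ lies in $N\cap m_i^\perp$ and has at least two elements. We put $m_\beta=\sum\beta_im_i$.

If $m_i$ is primitive, choose $n$ with $\langle n,m_i\rangle=1$, put $\xi=x^n$, and let
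\[U_i=\operatorname{Spec}\C[N\cap m_i^\perp][\xi,y]/(\xi y-h_i).\]
It is the disjoint union of $T$ and the divisor $E_i=\{\xi=0\}$. If $m_i$ is $r$ times a primitive vector $\bar m_i$, we choose $n$ with $\langle n,\bar m_i\rangle=1$ and put $\xi^r=x^n$. Then $U_i$ is the quotient stack of $\{\xi y=h_i\}$ by $\mu_r$, acting on $(\xi,y)$ with weights $(1,-1)$. This is the orbifold blowup of \cite{GPS}. Let $U$ be obtained by gluing the $U_i$ along $T$.

For a pair $(X,D)$ as in the introduction we take each $H_i$ connected and transverse to the toric strata. Let $m_i$ generate the ray of the divisor containing $H_i$, and let $h_i$ be an equation of $H_i$. Then $U=X\setminus D$. A K\"ahler form on $X$ can be chosen to be toric outside an arbitrarily small neighbourhood of the exceptional divisors (see \cite{AAK}). So any compact family of fibres $L_u$ is special Lagrangian for a suitable form, and the Maslov index of a disc is twice its intersection number with $D$ \cite{A1}. The moduli spaces below do not depend on the K\"ahler form, and we record classes by $t^\beta$ in place of areas.

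\subsection{Scattering diagrams}
For $n\in N_\R$ let $\partial_n$ be the derivation $z^m\mapsto\langle n,m\rangle z^m$. We have
\begin{equation}\label{bracket}
[z^m\partial_n,z^{m'}\partial_{n'}]=z^{m+m'}\big(\langle n,m'\rangle\partial_{n'}-\langle n',m\rangle\partial_n\big).
\end{equation}
Hence, for any subspace $V\subset N_\R$, the $z^m\partial_n$ with $n\in V\cap m^\perp$ span a Lie algebra $\mathfrak g_V$.

The relatively open cells of codimension $0$, $1$ and $2$ of a finite affine hyperplane arrangement are called \emph{chambers}, \emph{facets} and \emph{joints}. A cell $F$ is \emph{$m$-incoming} if $F+\R_{\ge0}m\subset F$. In particular every cell is $0$-incoming. Suppose that $m$ is tangent to a facet $F$. For general $p\in F$, the ray $p+\R_{\ge0}m$ runs through facets $F=F_0,\dots,F_l$ of one hyperplane, and $F_l$ is $m$-incoming. Two consecutive facets meet along a joint which is not tangent to $m$, and they are the only facets at this joint that are tangent to $m$. We call $F_0,\dots,F_l$ a \emph{chain} in the direction $m$.

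Fix $k\geq1$ and translation vectors $b=(b_1,\dots,b_s)\in M_\R^s$. We consider arrangements in $M_\R$ with rational slopes that contain the hyperplanes $\langle n-n',u-b_i\rangle=0$ for all $n\ne n'$ in $P_i$. On each chamber a single $n\in P_i$ minimizes $\langle n,u-b_i\rangle$. Let $\wt_i(F)$ be the lattice length of the difference between the minimizers on the two sides of a facet $F$. This is the weight along $F$ of the tropical hypersurface of $h_i$, translated by $b_i$.

\begin{defn}
A \emph{scattering diagram of order $k$} is such an arrangement together with real numbers $\Omega(\beta;F)$, for facets $F$ and $0<|\beta|\le k$, which vanish unless $m_\beta$ is tangent to $F$. We identify diagrams that agree on a common refinement. Put
\[\log f_F=\sum_\beta\Omega(\beta;F)\,t^\beta z^{m_\beta}.\]
A path crossing $F$ acts modulo $\fm^{k+1}$ by $z^m\mapsto z^mf_F^{\langle n_F,m\rangle}$, where $n_F\in N$ is the primitive normal that is negative on the direction of the path. The diagram is \emph{consistent} if path-ordered products depend only on the endpoints. It is \emph{normalized} if, whenever $F$ is $m_\beta$-incoming, $\Omega(\beta;F)$ is the coefficient of $t^\beta z^{m_\beta}$ in $\sum_i\wt_i(F)\log(1+t_iz^{m_i})$.
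\end{defn}

\begin{lemma}\label{unique}
There is at most one consistent normalized scattering diagram of order $k$.
\end{lemma}

\begin{proof}
Take two such diagrams on a common arrangement, and suppose that they agree in all degrees less than $|\beta|$. Let $\delta(F)$ be the difference of their numbers $\Omega(\beta;F)$. Comparing the products along a small loop around a joint gives $\sum_F\delta(F)n_F=0$, summed over the facets at the joint. Therefore $\delta$ is constant along any chain in the direction $m_\beta$. It vanishes on the last facet of the chain, so it vanishes everywhere.
\end{proof}

\subsection{The canonical wall structure}
The walls in \cite{AG} are closed convex cones. A wall whose function is a series in $t^\beta z^{m_\beta}$ is called incoming if it contains $m_\beta$.

\begin{theorem}[{\cite[Theorems 1.1 and 1.2]{AG}}]\label{AG}
Let $(X,D)$ be a log Calabi--Yau pair with a toric model. There is a consistent scattering diagram $\fD_{(X_\Sigma,H)}$ whose incoming walls are the cones of $\Sigma$ that contain $m_i$ and lie in the tropical hypersurface of $h_i$, with functions $(1+t_iz^{m_i})^{\wt_i}$. Its image under an explicit piecewise linear identification $\Upsilon$ of $M_\R$ with the tropicalization of $(X,D)$ is equivalent to the canonical wall structure.
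\end{theorem}

Let $\mathsf f_i$ be the class of an exceptional curve over $H_i$. On an incoming wall, $\Upsilon$ replaces $t_iz^{m_i}$ by $t^{\mathsf f_i}z^{-\Upsilon_*m_i}$. On any other wall it replaces $t^\beta z^{m_\beta}$ by $t^{\underline\beta}z^{\Upsilon_*m_\beta}$. Here $\underline\beta=\bar\beta-\sum\beta_i\mathsf f_i$, and $\bar\beta$ is a curve class on $X_\Sigma$ determined by $\beta$ and by the cone of $\Sigma$ containing the wall.

If a wall contains an $m_\beta$-incoming facet, then it contains $m_\beta$. So $\fD_{(X_\Sigma,H)}$ is normalized for $b=0$.

\section{Holomorphic discs in non-toric blowups}\label{s3}

\subsection{Blaschke products}
We identify the open disc with the upper half plane $\HH$, and place a boundary marked point at $\infty$. For $w\in\HH$ put
\[B_w(\zeta)=\frac{\zeta-w}{\zeta-\bar w}.\]
A disc \emph{with contact order $m\in M\setminus\{0\}$} is a holomorphic map to $U$ defined away from one interior point $w_0$, near which it is $B_{w_0}^m$ times a holomorphic map to $T$. A disc has \emph{class} $\beta$ if it meets each $E_i$ with total multiplicity $\beta_i$.

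\begin{lemma}\label{blaschke}
The holomorphic discs $f$ in $U$ of class $\beta$, with boundary on a fibre and $f(\infty)=x$, are the maps
\[f=x\prod_i\prod_{w\in\Delta_i}B_w^{m_i},\]
where the $\Delta_i$ are disjoint effective divisors of degrees $\beta_i$ on $\HH$ such that $h_i\circ f$ vanishes on $\Delta_i$ for each $i$. For contact order $m$ the same holds with an extra factor $B_{w_0}^m$, where $w_0\notin\bigcup\Delta_i$.
\end{lemma}

\begin{proof}
Put $\Delta_i=f^*E_i$. The function $x^n$ has order $\langle n,m_i\rangle$ along $E_i$. Dividing $f$ by the Blaschke product therefore gives a holomorphic disc in $T$ with boundary on a fibre, and this is constant by the maximum principle. Conversely, near $\Delta_i$ the coordinate $\xi$ of the product has divisor $\Delta_i$. So the product extends to $U_i$ exactly when $y=h_i/\xi$ is holomorphic.
\end{proof}

A \emph{label set} is a non-empty finite set $S$ in which each $a$ has a colour $i(a)\in\{1,\dots,s\}$ and a weight $j_a\geq1$. We put $m_a=j_am_{i(a)}$. We also allow one extra label $0$, of a colour of its own, with $m_0=m$. For $I\subset S$ write $m_I=\sum_{a\in I}m_a$. The class $\beta(S)\in\mathbb N^s$ records the total weight of each colour.

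Let $C_S$ be the space of $w\in\HH^S$ in which points of different colours are distinct, modulo the real affine automorphisms of $\HH$. Fixing any one point at $\sqrt{-1}$ identifies $C_S$ with an open subset of $\HH^{|S|-1}$. The resulting orientation does not depend on the point chosen. For $(x,w)\in T\times C_S$ put $f=x\prod_aB_{w_a}^{m_a}$ and
\[\phi_i=[f^n]_{n\in P_i},\qquad \ev_a=\phi_{i(a)}(w_a)\quad(a\ne0).\]
Here $\phi_i$ takes values in $\PP_i=\PP(\C^{P_i})$. The points of colour $i$ do not occur in $\phi_i$, because $P_i\subset m_i^\perp$. We regard $h_i$ as a section of $\cO(1)$ on $\PP_i$.

\subsection{Compactification}
Let $\overline C_S$ be the space of stable rooted trees of discs and spheres with interior marked points $w_a$. The root is a disc. Every other component is attached to its parent at its own point $\infty$. A disc is attached to a boundary point of a disc, and a sphere to an interior point of its parent. Marked points avoid the nodes, and they may coincide only if they have the same colour. Stability means that no component has continuous automorphisms, and that a sphere without children carries at least two colours.

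This is the bordered version of the genus zero spaces with colliding markings of \cite{H,BB}. Like the usual space of stable discs, it is a compact manifold with corners. A chart is given by the positions of the special points on each component, after normalization, and by one parameter $q$ for each node. One glues by
\[\zeta_{\mathrm{parent}}=\zeta_{\mathrm{node}}+q\,\zeta_{\mathrm{child}},\]
with $q\geq0$ at a boundary node and $q\in\C$ at an interior node. A change of chart multiplies the parameter of each surviving node by a smooth nowhere vanishing function. We write $q_I$ for the parameter of an interior node that has the set of labels $I$ beyond it.

\begin{lemma}\label{compact}
There is a compact oriented manifold with corners $\tC_S\to\overline C_S$ with the following properties.
\begin{enumerate}
\item The map is a diffeomorphism over the locus without spheres. The remainder has measure zero in $\tC_S$ and in $\partial\tC_S$.
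\item Let $\zeta$ be the coordinate of the component carrying $w_a$, where $a\neq0$. For $\zeta$ near $w_a$, the map $\phi_{i(a)}(\zeta)$ extends smoothly over $T\times\tC_S$, and it is holomorphic in $\zeta$.
\end{enumerate}
In particular $\ev_a:T\times\tC_S\to\PP_{i(a)}$ is smooth.
\end{lemma}

\begin{proof}
Let $c$ have a colour different from that of $a$. Consider the last component common to the paths from the root to $w_a$ and to $w_c$. On it, $\zeta$ and $w_c$ have distinct positions. If it is a disc, computing in its coordinate shows that $B_{w_c}(\zeta)$ is smooth and non-zero. If it is a sphere, compute in the coordinate of the last disc on the common path. Then $\zeta-\bar w_c$ is smooth and non-zero, while $\zeta-w_c$ is $\prod_{I\ni a,c}q_I$ times a smooth non-zero function. Hence the homogeneous coordinate of $\phi_{i(a)}(\zeta)$ indexed by $n$ is
\[\prod_{I\ni a}q_I^{\langle n,m_I\rangle}\]
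times a smooth non-zero function that is holomorphic in $\zeta$.

Take an orthant with one coordinate $v_I$ for each $I\subset S$. Subdivide it into smooth cones on which all the functions $\min_{n\in P_{i(a)}}\sum_{I\ni a}v_I\langle n,m_I\rangle$ are linear. In each chart of $\overline C_S$, replace the space of the $q_I$ by the toric modification given by the corresponding face. Multiplication of the $q_I$ by smooth units lifts to the modification through the torus action, so these charts glue to a manifold $\tC_S$. Locally on $\tC_S$ one of the above monomials divides all the others, which gives (2). The locus with spheres becomes a union of submanifolds of codimension two, transverse to the boundary. This gives (1) and extends the orientation.
\end{proof}

\subsection{Open Gromov--Witten invariants}
Suppose that all weights are $1$, and let $\beta=\beta(S)$. Let $\Delta_i$ be the sum of the marked points of colour $i$. The spaces
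\[\cE=\bigoplus_iH^0\big(\Delta_i,\phi_i^*\cO(1)\big)\]
form a smooth complex vector bundle of rank $|\beta|$ on $T\times\tC_S$, and the $h_i$ define a smooth section $\sigma$. Indeed, near a group of coinciding points $\zeta_a$ the fibre is $\C[\zeta]/\prod(\zeta-\zeta_a)$, and remainders depend smoothly on parameters by Cauchy's formula. By Lemma \ref{blaschke}, the zeros of $\sigma$ in $T\times C_S$ are the discs of class $\beta$ together with an ordering of each $\Delta_i$. The triple $(T\times\tC_S,\cE,\sigma)$ is our global Kuranishi chart. Evaluation at the boundary marked point is the projection to $T$.

\begin{defn}
Suppose also that $0\in S$, so that $\dim\tC_S=2|\beta|$, and that $\sigma$ has no zero on $\{x\}\times\partial\tC_S$. The \emph{open Gromov--Witten invariant} $\sn_{m,\beta}(x)$ is $1/\beta!$ times the signed number of zeros of a small transverse perturbation of $\sigma$ on $\{x\}\times\tC_S$.
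\end{defn}

If the zeros of $\sigma$ over $x$ are transverse and lie in $C_S$, this is simply the signed number of holomorphic discs through $x$.

\subsection{The multiple cover formula}
Identify a linear form on $\C^{P_i}$ with its vector of coefficients. Choose a smooth, compactly supported probability density $\rho_i$ on $(\C^*)^{P_i}$ that is invariant under rotating the phases of the coefficients. Choose a compact connected set $Q_i\subset(\C^*)^{P_i}$ containing $h_i$ and the support of $\rho_i$. The average of currents
\[\eta_i=\int[h=0]\,d\rho_i(h)\]
is a closed form on $\PP_i$. It is smooth, because the incidence variety $\{(y,h):h(y)=0\}$ submerses onto $\PP_i$.

On $T$ the function $\int\log|h(x)|\,d\rho_i(h)$ equals $R_i(\Log x)$ for a smooth function $R_i$, an averaged Ronkin function. By the Poincar\'e--Lelong formula, the pull-back of $\eta_i$ to $T$ is
\begin{equation}\label{eta}
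d\alpha\wedge d\nabla R_i.
\end{equation}
Here and below we pair $M$-valued forms with $N$-valued forms. Fix $r>0$ with the following property. Where one homogeneous coordinate $y_n$ exceeds $e^r$ times all the others in absolute value, the corresponding term of every $h\in Q_i$ exceeds the sum of the absolute values of its other terms. In this region $\eta_i=0$, and $\nabla R_i=-n$ by the mean value property.

For any label set define a form on $T$ by
\begin{equation}\label{omega}
\omega_S=\int_{\tC_S}\ \bigwedge_{a\ne0}\ev_a^*\eta_{i(a)}.
\end{equation}
In fibre integrals we write the fibre directions first. By Lemma \ref{compact}, $\omega_S$ is smooth and equals the integral over $C_S$. It is invariant under the compact torus. Choose forms $h_a$ independently according to $\rho_{i(a)}$. By the theorems of Sard and Fubini, the locus $\{h_a(\ev_a)=0\text{ for all }a\neq 0\}$ is almost always cut out transversally, and $\omega_S$ is the average of its push-forward to $T$.

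If $0\notin S$, then $\omega_S$ is a two-form. If $0\in S$, it is a function of $u=\Log x$, which we denote by $\nu_S(u)$. Put
\begin{equation}\label{tau}
\tau_{i,j}=\frac{(-1)^{j-1}}{j}\,t_i^{\,j},\qquad\tau^S=\prod_{a\ne0}\tau_{i(a),j_a},\qquad W_m=\sum_{S\ni0}\frac{\tau^S}{|\Aut S|}\,\nu_S\,z^{m_S}.
\end{equation}
Such sums run over isomorphism classes of label sets.

\begin{prop}\label{mcf}
Fix $m$, $\beta$ and $x\in L_u$, and assume the following.
\begin{itemize}
\item[$(*)$] For every $S\ni0$ of class $\beta$ and all $h_a\in Q_{i(a)}$, the equations $h_a(\ev_a)=0$ have no solution on $\{x\}\times\partial\tC_S$.
\end{itemize}
Then $\sn_{m,\beta}(x)$ is defined, and it is the coefficient of $t^\beta z^{m+m_\beta}$ in $W_m(u)$.
\end{prop}

\begin{proof}
Let $S\ni0$ have class $\beta$ and all weights $1$, and work over $x$. Let $\pi$ be a partition of $S\setminus\{0\}$ into blocks of one colour each. Let $S/\pi$ be the label set in which each block $J$ becomes a label of weight $|J|$. The locus $\tC_\pi\subset\tC_S$ where the points in each block coincide is a submanifold, and it serves as $\tC_{S/\pi}$. Let $\tC_\pi^\circ$ be its open subset where different blocks do not coincide.

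Evaluation at the points $w_J$ sends $\sigma|_{\tC_\pi}$ to the section $\sigma_\pi=(h_{i(J)}(\ev_J))_J$ of $\bigoplus_J\ev_J^*\cO(1)$. By $(*)$, neither $\sigma$ nor $\sigma_\pi$ vanishes on the boundary. Let $e_\pi$ be the relative Euler number of $\sigma_\pi$. Since $Q_i$ is connected, $(*)$ also shows that $e_\pi$ is unchanged when we replace each $h_{i(J)}$ by any $h_J\in Q_{i(J)}$. Averaging gives $e_\pi=\nu_{S/\pi}(u)$.

Let $\sigma'$ be a small generic perturbation of $\sigma$, with images $\sigma'_\pi$. On $\tC^\circ_\pi$, the bundle $\cE$ surjects onto the values at all the $w_J$ together with the first derivative at any one $w_J$ with $|J|\geq2$. We may therefore assume that $\sigma_\pi'$ is transverse to zero on $\tC_\pi^\circ$, and that these derivatives are non-zero at its zeros.

A zero of $\sigma'_\pi$ on $\tC_\pi$ is the same as a zero of $\sigma'_{\pi'}$ on $\tC_{\pi'}^\circ$ for some partition $\pi'\geq\pi$, that is, coarser than or equal to $\pi$. Near such a zero, represent $\sigma'$ on a block of $\pi'$ by a polynomial $\varphi(\zeta)$. For two blocks $J,J'$ of $\pi$ inside that block,
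\[\varphi(\zeta_J)-\varphi(\zeta_{J'})=(\zeta_J-\zeta_{J'})\cdot(\text{a nowhere vanishing function}).\]
The differences $\zeta_J-\zeta_{J'}$ give complex normal coordinates to $\tC_{\pi'}$ in $\tC_\pi$. So the zero is transverse for $\sigma_\pi'$, with the same sign as for $\sigma'_{\pi'}$. Writing $o_\pi$ for the signed number of zeros of $\sigma'_\pi$ on $\tC^\circ_\pi$, we obtain $e_\pi=\sum_{\pi'\geq\pi}o_{\pi'}$.

The zeros of $\sigma'$ itself are exactly those counted by $o_\pi$ for the partition into singletons. M\"obius inversion on the lattice of partitions gives
\[\beta!\,\sn_{m,\beta}(x)=\sum_\pi\nu_{S/\pi}(u)\prod_{J\in\pi}(-1)^{|J|-1}(|J|-1)!.\]
There are $\beta!/(|\Aut S'|\prod_{a\neq0}j_a!)$ partitions with $S/\pi\cong S'$, and the result follows.
\end{proof}

The multiple cover factor $(-1)^{j-1}/j$ thus comes from inclusion--exclusion. It passes from ordered tuples of arbitrary zeros of $h_i\circ f$ to divisors on which $h_i\circ f$ vanishes.

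\section{The wall-crossing connection}\label{s4}

It will be useful to translate the centres independently of each other. For $b_a\in M_\R$, let $e^{b_a}\in T$ be the positive real point with $\Log e^{b_a}=-b_a$, and replace $x$ by $e^{b_a}x$ in $\ev_a$. Then \eqref{omega} defines a smooth form on $T\times M_\R^{S\setminus\{0\}}$. We put $\widehat B=M_\R\times M_\R^{S\setminus\{0\}}$, with coordinates $u$ and $b=(b_a)$. Forms attached to subsets of $S$ are pulled back to $\widehat B$.

\begin{lemma}\label{type}
If $0\notin S$, then $\omega_S=d\alpha\wedge A_S$ for an $N_\R$-valued one-form $A_S$ on $\widehat B$.
\end{lemma}

\begin{proof}
The involution $(x,w)\mapsto(\bar x,-\bar w)$ conjugates each $\ev_a$, so it changes the sign of each $\ev_a^*\eta_{i(a)}$. It multiplies the orientation of $C_S$ by $(-1)^{|S|-1}$. Hence $\omega_S$ is odd under $\alpha\mapsto-\alpha$. A torus-invariant two-form with this property has exactly one factor $d\alpha$ in each term.
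\end{proof}

The component with two factors $d\alpha$ would be the Floer obstruction of $L_u$. For its vanishing by an involution, compare \cite{S}.

\begin{prop}\label{stokes}
For every label set,
\[d\omega_S=-\sum_{S=I\sqcup J}\langle A_I,m_J\rangle\wedge\omega_J,\]
where the sum runs over splittings into non-empty parts with $0\notin I$.
\end{prop}

\begin{proof}
The integrand of \eqref{omega} is closed and $\tC_S$ has even dimension. So $-d\omega_S$ is the integral of the same form over $\partial\tC_S$. Up to measure zero, the boundary is the union of the faces $\R\times C_I\times C_J$, on which a disc carrying $I$ is attached at $y\in\R$ to a root disc carrying $J$.

Fix one point of $J$ at $\sqrt{-1}$, and write one point of $I$ as $y+\sqrt{-1}\,q$. Near the face, the orientation is $dy\wedge dq$ times those of $C_I$ and $C_J$. Thus the face is oriented by increasing $y$.

On the face, $B_{w_a}(w_c)=1$ and $B_{w_c}(w_a)=B_{w_c}(y)$ for $a\in I$ and $c\in J$. So the evaluation maps of $J$ are those of $T\times C_J$. The evaluation maps of $I$ are those of $T\times C_I$, taken at the point
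\[x'=x\prod_{c\in J}B_{w_c}(y)^{m_c}.\]
Integrating over $C_I$ leaves the pull-back of $\omega_I$ by $x'$. We have
\[\Log x'=u,\qquad d\alpha(x')=d\alpha+\sum_{c\in J}m_c\,d\chi_c,\qquad \chi_c=\tfrac1{2\pi}\arg B_{w_c}(y),\]
and each $\chi_c$ increases by $1$ as $y$ runs over $\R$.

If $0\in I$, the pull-back is a function of $(u,b)$, and the integral over $y$ is zero. If $0\notin I$, Lemma \ref{type} shows that the pull-back is $\omega_I+\sum_cd\chi_c\wedge\langle A_I,m_c\rangle$. Its integral over $y$ is $\langle A_I,m_J\rangle$. The remaining integral over $C_J$ gives $\omega_J$.
\end{proof}

\begin{defn}
The \emph{wall-crossing connection} is $d+A$, where
\[A=\sum_{S\not\ni0}\frac{\tau^S}{|\Aut S|}\,z^{m_S}\partial_{A_S}.\]
Setting $b_a=b_{i(a)}$, we regard $A$ and $W_m$ as defined on $M_\R\times M_\R^s$. In the introduction, $A$ is restricted to $b=0$.
\end{defn}

The weights are those dictated by Proposition \ref{mcf}. By \eqref{eta}, the label sets with one element contribute $\sum_i\log(1+t_iz^{m_i})\,\partial_{d\nabla R_i}$.

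Identities for $A$ can be checked one label set at a time. Treat the $\tau_{i,j}$ as independent variables, fix $S$, and take variables $\epsilon_a$ with $\epsilon_a^2=0$. Substitute
\begin{equation}\label{polar}
\tau_{i,j}\longmapsto\sum_{a\in S:\ i(a)=i,\ j_a=j}\epsilon_a.
\end{equation}
For $0\notin S$ this sends $A$ to the restriction of
\[A^S=\sum_{\emptyset\neq I\subset S}\epsilon_Iz^{m_I}\partial_{A_I},\qquad\epsilon_I=\prod_{a\in I}\epsilon_a,\]
which is defined on all of $\widehat B$. For any series, the coefficient of $\epsilon_S$ after the substitution is $|\Aut S|$ times the coefficient of $\tau^S$ before it.

\begin{corollary}\label{flat}
The connections $d+A^S$ and $d+A$ are flat, and $(d+A)W_m=0$.
\end{corollary}

\begin{proof}
For $0\notin S$, Proposition \ref{stokes} reads $dA_S=-\sum\langle A_I,m_J\rangle\wedge A_J$. By \eqref{bracket} this says that $dA^S+A^S\wedge A^S=0$. For $0\in S$ it reads $d\nu_S=-\sum\langle A_I,m_J\rangle\nu_J$. Now apply \eqref{polar}.
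\end{proof}

\section{Scattering diagrams and broken lines}\label{s5}

\subsection{Tropical discs from holomorphic discs}
For a linear form $\ell$ on $\widehat B$, let $n_\ell\in N_\R$ be its part in the variable $u$, and write $\ell(m)=\langle n_\ell,m\rangle$. We attach a finite set $\cL(I)$ of linear forms to each label set $I\not\ni0$. Put
\[\cL(\{a\})=\{\langle n-n',u-b_a\rangle:n\neq n'\in P_{i(a)}\}.\]
For $|I|\geq2$, take all splittings $I=I_1\sqcup I_2$ into non-empty parts, and all $\ell_1\in\cL(I_1)$ and $\ell_2\in\cL(I_2)$. Include in $\cL(I)$ the form
\[\ell=\begin{cases}\ell_1&\text{if }\ell_1(m_I)=0,\\ \ell_1(m_I)\ell_2-\ell_2(m_I)\ell_1&\text{otherwise.}\end{cases}\]

By induction, every $\ell\in\cL(I)$ satisfies $\ell(m_I)=0$ and $n_\ell\neq0$. Indeed, if $n_\ell=0$ in the second case, then $n_{\ell_1}$ and $n_{\ell_2}$ are proportional. So $\ell_1$ vanishes on both $m_{I_1}$ and $m_{I_2}$, which is a contradiction. Moreover $\ell$ depends only on the differences $u-b_a$ with $a\in I$. Since $n_\ell\neq0$, it involves at least one such $b_a$. Hence
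\begin{equation}\label{disjoint}
\text{if $I\cap J=\emptyset$, no form in $\cL(I)$ is proportional to a form in $\cL(J)$.}
\end{equation}

The pseudo-hyperbolic distance $\delta(w,w')=|B_{w'}(w)|$ is a metric on $\HH$ with values less than $1$. For a configuration of distinct points put $G_{ac}=-\log\delta(w_a,w_c)$. Then $\ev_a$ is the image in $\PP_{i(a)}$ of a point of $T$ lying over $u_a-b_a$, where
\begin{equation}\label{ua}
u_a=u+\sum_{c\neq a}G_{ac}\,m_c.
\end{equation}
If the integrand of \eqref{omega} is non-zero at this configuration, no coordinate of $\ev_a$ dominates. Thus
\begin{equation}\label{near}
\text{for each $a\neq0$ there is $\ell\in\cL(\{a\})$ with }|\ell(u_a,b)|\le r.
\end{equation}

\begin{lemma}\label{trop}
There is a constant $K$, depending only on $S$, $r$ and the blowup data, with the following property. Let $\delta$ be any metric on $S$ with values at most $1$, put $G=-\log\delta$, and suppose that the points \eqref{ua} satisfy \eqref{near}.
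\begin{enumerate}
\item If $0\notin S$, then $|\ell(u,b)|\le K$ for some $\ell\in\cL(S)$.
\item If $|S|\geq2$, there are $g\geq0$ and a splitting $S=I_1\sqcup I_2$ into non-empty parts such that each part $I_j$ not containing $0$ has a form $\ell_j\in\cL(I_j)$ with $|\ell_j(u+gm_S,b)|\le K$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use induction on $|S|$, for all $r$ at once. For $|S|=1$ there is nothing to prove. Otherwise let $e^{-g}$ be the diameter of $S$. Join two labels when their distance is less than $e^{-g}/|S|$. By the triangle inequality this graph is disconnected. So there is a splitting $S=I_1\sqcup I_2$ with
\[g\le G_{ac}\le g+\log|S|\qquad(a\in I_1,\ c\in I_2).\]
For $a\in I_j$ it follows that
\[u_a=(u+gm_S)+\sum_{c\in I_j\setminus\{a\}}(G_{ac}-g)\,m_c-gm_a+O(1),\]
with an error bounded in terms of the vectors $m_c$. The forms in $\cL(\{a\})$ vanish on $m_a$. Thus $I_j$ satisfies the hypothesis for the metric $e^g\delta$, the point $u+gm_S$ and a larger $r$. Statement (1) for $I_j$ now gives (2) for $S$.

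If $0\notin S$, the form $\ell\in\cL(S)$ built from $\ell_1$ and $\ell_2$ is bounded at $(u+gm_S,b)$. Since $\ell(m_S)=0$, it is bounded at $(u,b)$. This is (1).
\end{proof}

Fix $k$. From now on $K\geq r$ denotes a constant that works, with $r+1$ in place of $r$, for all label sets with $|\beta(S)|\le k$. By (1), the form $A_S$ vanishes wherever $|\ell|>K$ for all $\ell\in\cL(S)$.

\subsection{Independently translated centres}
Fix $S\not\ni0$ with $|\beta(S)|\le k$. Let $\widehat\cH$ be the arrangement in $\widehat B$ of the hyperplanes $\ell=0$, for $\ell\in\cL(I)$ and $I\subset S$. In each chamber, the points where all these forms have absolute value greater than $K$ form a non-empty convex set, on which $A^S=0$. Parallel transport between these sets attaches an automorphism to each pair of chambers. By flatness, the automorphisms compose to the identity around every loop.

\begin{lemma}\label{facet}
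Let $\widehat F$ be a facet of $\widehat\cH$ in the hyperplane $\ell=0$. The automorphism for crossing $\widehat F$ is
\[\exp\sum_{I\subset S}\epsilon_Iz^{m_I}\partial_{c_I(\widehat F)},\qquad c_I(\widehat F)\in N_\R,\]
and the following hold.
\begin{enumerate}
\item $c_I(\widehat F)=0$ unless $\ell(m_I)=0$.
\item $c_I(\widehat F)=0$ if $|I|\geq2$ and $\widehat F$ is $m_I$-incoming.
\item $c_I(\widehat F)\in\R\,n_\ell$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $\hat p\in\widehat F$ and a segment $\gamma$ centred at $\lambda\hat p$ and transverse to $\widehat F$. Its direction and length are independent of $\lambda$, and it is so long that the forms vanishing on $\widehat F$ have absolute value greater than $K$ at its ends. For large $\lambda$, all the other forms have absolute value greater than $K$ along $\gamma$.

So $A_I|_\gamma=0$ unless $\cL(I)$ contains a multiple of $\ell$. By \eqref{disjoint} any two such sets $I$ intersect, and the product of their monomials $\epsilon_I$ is zero. The path-ordered exponential therefore stops at first order. This gives the formula with $c_I=-\int_\gamma A_I$, and it gives (1).

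For (2), suppose that $A_I$ is non-zero at a point $\hat p'$ of $\gamma$. Lemma \ref{trop}(2) gives $g\geq0$ and two forms, attached to disjoint sets, that are bounded by $K$ at $\hat p'+gm_I$. By \eqref{disjoint} one of them, say $\ell'$, does not vanish on $\widehat F$. After a change of sign it is positive on $\widehat F$. Then $\ell'(m_I)\geq0$, because $\widehat F$ is $m_I$-incoming. Hence $\ell'(\hat p'+gm_I)\geq\lambda\ell'(\hat p)-O(1)$, which is impossible for large $\lambda$.

We prove (3) by induction on $|I|$. For $I=\{a\}$, equation \eqref{eta} gives
\begin{equation}\label{single}
c_{\{a\}}=-\int_\gamma d\nabla R_{i(a)}=n_+-n_-,
\end{equation}
where $n_-$ and $n_+$ minimize $\langle n,u-b_a\rangle$ on $P_{i(a)}$ at the start and the end of $\gamma$. If they differ, then $\langle n_+-n_-,u-b_a\rangle$ changes sign along $\gamma$, so it is a multiple of $\ell$.

Now let $|I|\geq2$, and set $\epsilon_a=0$ for $a\notin I$. By (1) we may assume that $m_I$ is tangent to $\widehat F$. Take a chain in the direction $m_I$ starting from $\widehat F$. By (2), $c_I$ vanishes on its last facet. So it suffices to show that $c_I$ changes by a multiple of $n_\ell$ at each joint of the chain.

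Let $V$ be spanned by the $n_{\ell'}$, for the linear forms $\ell'$ that vanish on the joint. Then $\dim V\le2$, and $V\cap m_I^\perp=\R n_\ell$ because the joint is not tangent to $m_I$. By induction and (1), all terms with $I'\subsetneq I$ on the facets at this joint lie in $\mathfrak g_V$, with coefficients $\epsilon_{I'}$. The terms in $\epsilon_I$ are central, and by (1) they occur only on the two facets of the chain. The product around the joint is the identity. So the difference of these two terms is, up to sign, the $\epsilon_I$-part of the logarithm of the product of the lower terms. This logarithm lies in $\mathfrak g_V$, so the difference lies in $\epsilon_Iz^{m_I}\partial_{V\cap m_I^\perp}$, as required.
\end{proof}

\subsection{The comparison theorem}
For $b\in M_\R^s$, let $\cH_k(b)$ be the arrangement in $M_\R$ of the hyperplanes $\ell(u,b)=0$. Here $\ell\in\cL(S)$, $|\beta(S)|\le k$, and we set $b_a=b_{i(a)}$. These are hyperplanes because $n_\ell\neq0$.

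\begin{theorem}\label{main}
For any blowup data and any $b\in M_\R^s$, there is a consistent normalized scattering diagram $\fD(b)$ of order $k$ on $\cH_k(b)$ with the following property. Let $p,p'$ lie in chambers and let $\lambda$ be large. Then the parallel transport of $d+A$ from $(\lambda p,\lambda b)$ to $(\lambda p',\lambda b)$ equals, modulo $\fm^{k+1}$, the path-ordered product of $\fD(b)$ from $p$ to $p'$.
\end{theorem}

The diagram is unique by Lemma \ref{unique}. In particular it does not depend on the densities $\rho_i$.

\begin{proof}
By Lemma \ref{trop}(1), the transport is independent of large $\lambda$ and depends only on the chambers of $p$ and $p'$. Consistency will follow from flatness. It remains to compute the transport across a facet $F$ of $\cH_k(b)$.

Fix $S\not\ni0$ with $|\beta(S)|\le k$, and make the substitution \eqref{polar}. Take a short segment crossing $F$ at a point $p$, and move it slightly into general position in $\widehat B$. It then crosses only facets $\widehat F$ of $\widehat\cH$ whose hyperplanes $\ell=0$ pass through $(p,b)$. These hyperplanes contain $F\times\{b\}$, so $n_\ell\in\R n_F$. By Lemma \ref{facet}(1),(3) and \eqref{bracket}, the automorphisms of these facets commute. Their product has the form
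\[\exp\sum_{I\subset S}\Omega_I(F)\,\epsilon_Iz^{m_I}\partial_{n_F},\]
with real numbers $\Omega_I(F)$ that vanish unless $m_I$ is tangent to $F$.

Suppose that $F$ is $m_S$-incoming. Then so is each facet $\widehat F$ that is crossed. Indeed, a form $\ell'$ of the arrangement that vanishes on $F\times\{b\}$ has $\ell'(m_S)=0$. Any other has the same sign on $\widehat F$ as on $F\times\{b\}$, and $\ell'(m_S)$ is zero or has that sign. So $\Omega_S(F)=0$ for $|S|\geq2$, by Lemma \ref{facet}(2). For $S=\{a\}$, equation \eqref{single} gives $\Omega_S(F)=\wt_{i(a)}(F)$, because $n_+-n_-$ is negative on the direction of crossing.

Undoing \eqref{polar}, we find that the transport across $F$ is $\exp(\log f_F\cdot\partial_{n_F})$, where
\[\log f_F=\sum_{S\not\ni0}\frac{\tau^S}{|\Aut S|}\,\Omega_S(F)\,z^{m_S}.\]
If $F$ is $m_\beta$-incoming, only label sets with one element contribute to the coefficient of $t^\beta$. Since $\sum_j\tau_{i,j}z^{jm_i}=\log(1+t_iz^{m_i})$, the diagram is normalized.
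\end{proof}

\begin{proof}[Proof of Theorem \ref{intro1}]
Take $b=0$. Flatness is Corollary \ref{flat}. Statement (1) is Lemma \ref{trop}(1), after enlarging $K$ to pass from linear forms to distances. The part of each chamber at distance greater than $K$ from the hyperplanes is convex and is preserved by scaling with $\lambda\geq1$. So Theorem \ref{main} computes the transport between any two such points. By Lemma \ref{unique}, $\fD(0)=\fD_{(X_\Sigma,H)}$ to every order. Theorem \ref{AG} then gives the canonical wall structure.
\end{proof}

\begin{remark}
By Lemma \ref{blaschke}, $L_u$ bounds a disc with $|\beta|=\beta_i=1$ exactly when $u$ lies in the amoeba of $h_i$. In dimension at least three this amoeba usually has interior points. So the fibres bounding Maslov index zero discs cannot in general be confined to hyperplanes.
\end{remark}

We call the numbers $\Omega(\beta;F)$ of $\fD(0)$ the \emph{Maslov index zero open Gromov--Witten invariants}. A wall of the canonical wall structure has function $\exp(k_{\boldsymbol\tau}N_{\boldsymbol\tau,\underline\beta}\,t^{\underline\beta}z^{-v})$. Here $\boldsymbol\tau$ is a wall type with contact order $v$, $k_{\boldsymbol\tau}$ is its multiplicity, and $N_{\boldsymbol\tau,\underline\beta}$ is the punctured invariant \cite{GS,AG}.

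\begin{corollary}\label{openclosed}
Let $(X,D)$ have a toric model, and let $\beta$ have at least two non-zero entries. Let $p$ be a general point of a facet $F$ tangent to $m_\beta$. Then
\[\Omega(\beta;F)=\sum_{\boldsymbol\tau}k_{\boldsymbol\tau}N_{\boldsymbol\tau,\underline\beta},\]
where $\boldsymbol\tau$ runs over the wall types with contact order $-\Upsilon_*m_\beta$ whose walls contain $\Upsilon(p)$.
\end{corollary}

\begin{proof}
Equivalent diagrams have the same product of wall functions at a general point. The incoming walls do not contribute to $\Omega(\beta;F)$. The class $\underline\beta$ meets the $i$-th exceptional divisor in degree $\beta_i$, so it determines $\beta$ and is not a multiple of any $\mathsf f_i$. Now compare coefficients in Theorem \ref{AG}.
\end{proof}

\subsection{Discs of Maslov index two}
A \emph{broken line} \cite{CPS,GHK} with asymptotic direction $m$ and endpoint $p$ is a piecewise linear path $(-\infty,0]\to M_\R$ that ends at $p$ and avoids cells of codimension at least two. Each segment carries a monomial $c\,t^\beta z^{m'}$ and has velocity $-m'$. The first monomial is $z^m$. Bends occur on facets, and the new monomial is a term in the image of the old one under crossing the facet. The \emph{weight} $c$ and the \emph{class} $\beta$ of the broken line are read from its last monomial.

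\begin{theorem}\label{broken}
Let $p$ be general, $|\beta|\le k$, and $\lambda$ large. For the translated polynomials $h_i(e^{\lambda b_i}x)$ and any $x\in L_{\lambda p}$, the invariant $\sn_{m,\beta}(x)$ is defined. It is the sum of the weights of the broken lines of $\fD(b)$ of class $\beta$ with asymptotic direction $m$ and endpoint $p$. It suffices that $|\ell(\lambda p,\lambda b)|>K$ for all the forms $\ell$ defining $\cH_k(b)$.
\end{theorem}

Taking $b=0$ gives Theorem \ref{intro2}.

\begin{proof}
We first check condition $(*)$ of Proposition \ref{mcf}. Suppose that there is a solution on $\partial\tC_S$. Choose a boundary node, and let $I$ be the set of labels on the side of it that does not contain $0$. This set is non-empty by stability. Approach the solution by configurations of distinct points. Then $G_{ac}\to0$ for $a\in I$ and $c\notin I$. So \eqref{near} eventually holds for the label set $I$ alone, with $r+1$ in place of $r$. By Lemma \ref{trop}(1), this contradicts the assumption on $\lambda$.

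Thus $\sn_{m,\beta}(x)$ is the coefficient of $t^\beta z^{m'}$ in $W_m(\lambda p,\lambda b)$, where $m'=m+m_\beta$. Denote it by $\sn(\beta;p)$. By Corollary \ref{flat} and Theorem \ref{main}, it depends only on the chamber of $p$, and the series $\sum_\beta\sn(\beta;p)t^\beta z^{m+m_\beta}$ transforms by the wall-crossing of $\fD(b)$. Clearly $\sn(0;p)=1$.

Suppose that $\beta\neq0$ and that the chamber of $p$ is $m'$-incoming. Then
\[|\ell(\lambda p+gm',\lambda b)|\geq|\ell(\lambda p,\lambda b)|>K\]
for all $g\geq0$ and all $\ell$. Let $S\ni0$ have class $\beta$, so that $m_S=m'$. One of the two parts in Lemma \ref{trop}(2) does not contain $0$. Hence the integrand of $\nu_S$ vanishes, and $\sn(\beta;p)=0$.

For arbitrary general $p$, the ray $p+\R_{\geq0}m'$ ends in an $m'$-incoming chamber. So for $\beta\neq0$, the number $\sn(\beta;p)$ is the sum of the jumps of this coefficient as we come back along the ray to $p$. The jump at a facet $F$ is the coefficient of $t^\beta z^{m'}$ in
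\[\sum_{\beta'<\beta}\sn(\beta';p')\,t^{\beta'}z^{m+m_{\beta'}}f_F^{\langle n_F,m+m_{\beta'}\rangle},\]
where $p'$ lies just before the crossing. Now expand each $\sn(\beta';p')$ in the same way, along the ray from the crossing point in the direction $m+m_{\beta'}$. A contributing direction has the same pairing with $n_F$ as $m'$, so this ray starts into the chamber of $p'$. For general $p$, none of these finitely many rays meets a cell of codimension at least two. The process stops at class $0$, and the terms of the resulting sum are exactly the broken lines with their weights.
\end{proof}

\begin{remark}\label{faithful}
We have $W_m\equiv z^m$ modulo $\fm$, so the $W_m$ together with $1$ form a basis over $\R[t_1,\dots,t_s]/\fm^{k+1}$. The wall-crossing between two chambers is therefore the only automorphism that carries the series $\sum_\beta\sn_{m,\beta}t^\beta z^{m+m_\beta}$ of one chamber to those of the other, for all $m$. So the canonical wall structure is also determined by the invariants $\sn_{m,\beta}$ of $(X,D)$ itself.
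\end{remark}

\section{Application to surfaces and cluster varieties}\label{s6}

Suppose now that $h_i=x^{n_i}-q_i$ with $q_i\in\C^*$, and that there are $\kappa_i>0$ with
\begin{equation}\label{skew}
\kappa_i\langle n_i,m_j\rangle=-\kappa_j\langle n_j,m_i\rangle\qquad\text{for all }i,j.
\end{equation}
Choose $b_i$ with $\langle n_i,b_i\rangle=-\log|q_i|$, and put
\[\ell_\beta(u,b)=\sum_i\beta_i\kappa_i\langle n_i,u-b_i\rangle.\]
Up to a scalar, $h_i$ is the translate by $b_i$ of $x^{n_i}-q_i/|q_i|$. For this last polynomial, choose $\rho_i$ and $Q_i$ inside the set of $c_0+c_1x^{n_i}$ with $\big|\log|c_0/c_1|\big|\le\varepsilon$.

\begin{theorem}\label{exact}
Assume that $\ell_\beta(\cdot,b)$ is not identically zero for $0<|\beta|\le k$. Let $p,p'$ be general points of $M_\R$. For small $\varepsilon$, the parallel transport of $d+A$ from $(p,b)$ to $(p',b)$ is the path-ordered product of $\fD(b)$ modulo $\fm^{k+1}$. For $x\in L_p$ and $|\beta|\le k$, the invariant $\sn_{m,\beta}(x)$ is defined and is the weighted number of broken lines of class $\beta$ with asymptotic direction $m$ and endpoint $p$.
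\end{theorem}

\begin{proof}
Let $0\notin S$ and $\beta=\beta(S)$. On the support of the integrand of $\omega_S$ we have $|\langle n_{i(a)},u_a-b_{i(a)}\rangle|\le\varepsilon$. Add the linear forms with weights $j_a\kappa_{i(a)}$. The terms $G_{ac}$ in \eqref{ua} cancel, by \eqref{skew} and the symmetry of $G$. We get
\begin{equation}\label{thin}
|\ell_\beta(u,b)|\le\varepsilon\sum_i\beta_i\kappa_i.
\end{equation}
Choose $\varepsilon$ so that \eqref{thin} fails at $p$ and $p'$ for all $0<|\beta|\le k$. It then fails at $(\lambda p,\lambda b)$ and $(\lambda p',\lambda b)$ for all $\lambda\geq1$. So $A$ vanishes modulo $\fm^{k+1}$ along these two paths. By flatness, the transport at $\lambda=1$ equals the transport at large $\lambda$, which is given by Theorem \ref{main}. Likewise $W_m(p,b)=W_m(\lambda p,\lambda b)$.

Finally, $(*)$ holds at $p$. Otherwise, arguing as in the proof of Theorem \ref{broken}, the labels $I$ on one side of a boundary node would give \eqref{thin} for $\beta(I)$ in the limit. The last statement now follows from Proposition \ref{mcf} and Theorem \ref{broken}.
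\end{proof}

\subsection{Surfaces}
In dimension two, a blowup of multiplicity $r_i$ at a point of the divisor of a primitive vector $\bar m_i$ has $m_i=r_i\bar m_i$ and $n_i=\det(\bar m_i,\cdot)$. Condition \eqref{skew} holds with $\kappa_i=r_i$, and no $\ell_\beta$ vanishes identically when the $|q_i|$ are generic. The diagram of \cite{GPS} consists of the lines $b_i+\R m_i$ with functions $1+t_iz^{m_i}$, together with outgoing rays. With our sign convention these rays point in the directions $-m_\beta$. This diagram is normalized, so it is $\fD(b)$. Theorem \ref{exact} therefore proves the second assertion of Theorem \ref{intro3}.

\subsection{Cluster varieties}
Take fixed data and a seed as in \cite{GHKK}, with lattices $N^\circ$ and $M^\circ$, skew form $\{\cdot,\cdot\}$, basis $e_i$ and multipliers $d_i$. Assume that $v_i=\{e_i,\cdot\}\in M^\circ$ is non-zero for every mutable index $i$. For these indices put
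\[M=M^\circ,\qquad m_i=v_i,\qquad h_i=1+x^{d_ie_i}.\]
By \cite[Section 3]{GHK2}, this is the toric model of the Langlands dual $\mathcal X$-variety, for the opposite sign of the skew form.

\begin{corollary}\label{cluster}
For these data, the wall-crossing of Maslov index zero discs is the cluster scattering diagram with principal coefficients $t_i$. For very general $p$ and any $x\in L_p$, its theta functions are
\[\vartheta_{p,m}=\sum_\beta\sn_{m,\beta}(x)\,t^\beta z^{m+\sum\beta_iv_i}.\]
\end{corollary}

\begin{proof}
We have $\langle d_ie_i,v_j\rangle=d_i\{e_j,e_i\}$, so \eqref{skew} holds with $\kappa_i=1/d_i$. We may take $b=0$. Then $\ell_\beta=\langle\sum\beta_ie_i,u\rangle$ is non-zero for $\beta\neq0$. By \cite[Theorem 1.12]{GHKK}, the cluster scattering diagram with principal coefficients, drawn in $M^\circ_\R$, is consistent and consists of the walls $(e_i^\perp,1+t_iz^{v_i})$ and outgoing walls. It is therefore normalized, and it equals $\fD(0)$ to every order by Lemma \ref{unique}. Its theta functions are by definition sums over broken lines. Apply Theorem \ref{exact} for each $k$.
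\end{proof}

\begin{thebibliography}{GHKK}

\bibitem[AAK]{AAK} M. Abouzaid, D. Auroux and L. Katzarkov, \emph{Lagrangian fibrations on blowups of toric varieties and mirror symmetry for hypersurfaces}, Publ. Math. IH\'ES 123 (2016).

\bibitem[AG]{AG} H. Arg\"uz and M. Gross, \emph{The higher dimensional tropical vertex}, Geom. Topol. 26 (2022), arXiv:2007.08347.

\bibitem[A1]{A1} D. Auroux, \emph{Mirror symmetry and T-duality in the complement of an anticanonical divisor}, J. G\"okova Geom. Topol. 1 (2007).

\bibitem[A2]{A2} D. Auroux, \emph{Holomorphic discs of negative Maslov index and extended deformations in mirror symmetry}, arXiv:2309.13010.

\bibitem[BCHL]{BCHL} S. Bardwell-Evans, M.-W. Cheung, H. Hong and Y.-S. Lin, \emph{Scattering diagrams from holomorphic discs in log Calabi-Yau surfaces}, arXiv:2110.15234.

\bibitem[BB]{BB} V. Blankers and S. Bozlee, \emph{On compactifications of $\mathcal M_{g,n}$ with colliding markings}, arXiv:2208.09745.

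\bibitem[CPS]{CPS} M. Carl, M. Pumperla and B. Siebert, \emph{A tropical view on Landau--Ginzburg models}, preprint, 2010.

\bibitem[CLM]{CLM} K. Chan, N. C. Leung and Z. N. Ma, \emph{Scattering diagrams from asymptotic analysis on Maurer--Cartan equations}, arXiv:1807.08145.

\bibitem[CO]{CO} C.-H. Cho and Y.-G. Oh, \emph{Floer cohomology and disc instantons of Lagrangian torus fibers in Fano toric manifolds}, Asian J. Math. 10 (2006).

\bibitem[F]{F} K. Fukaya, \emph{Cyclic symmetry and adic convergence in Lagrangian Floer theory}, Kyoto J. Math. 50 (2010).

\bibitem[FOOO]{FOOO} K. Fukaya, Y.-G. Oh, H. Ohta and K. Ono, \emph{Lagrangian Floer theory on compact toric manifolds I}, Duke Math. J. 151 (2010).

\bibitem[Gr]{Gr} Y. Groman, \emph{Closed-string reconstruction of SYZ mirrors}, arXiv:2612.51089.

\bibitem[GHK]{GHK} M. Gross, P. Hacking and S. Keel, \emph{Mirror symmetry for log Calabi--Yau surfaces I}, Publ. Math. IH\'ES 122 (2015).

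\bibitem[GHK2]{GHK2} M. Gross, P. Hacking and S. Keel, \emph{Birational geometry of cluster algebras}, Algebr. Geom. 2 (2015).

\bibitem[GHKK]{GHKK} M. Gross, P. Hacking, S. Keel and M. Kontsevich, \emph{Canonical bases for cluster algebras}, J. Amer. Math. Soc. 31 (2018).

\bibitem[GPS]{GPS} M. Gross, R. Pandharipande and B. Siebert, \emph{The tropical vertex}, Duke Math. J. 153 (2010).

\bibitem[GS]{GS} M. Gross and B. Siebert, \emph{The canonical wall structure and intrinsic mirror symmetry}, Invent. Math. 229 (2022).

\bibitem[H]{H} B. Hassett, \emph{Moduli spaces of weighted pointed stable curves}, Adv. Math. 173 (2003).

\bibitem[KY]{KY} S. Keel and T. Y. Yu, \emph{The Frobenius structure theorem for affine log Calabi--Yau varieties containing a torus}, Ann. of Math. 198 (2023).

\bibitem[K]{K} M. Kontsevich, \emph{Deformation quantization of Poisson manifolds}, Lett. Math. Phys. 66 (2003).

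\bibitem[KS]{KS} M. Kontsevich and Y. Soibelman, \emph{Wall-crossing structures in Donaldson--Thomas invariants, integrable systems and mirror symmetry}, in Homological mirror symmetry and tropical geometry, Springer, 2014.

\bibitem[LMY]{LMY} N. C. Leung, Z. N. Ma and M. B. Young, \emph{Refined scattering diagrams and theta functions from asymptotic analysis of Maurer--Cartan equations}, arXiv:1902.05765.

\bibitem[L]{L} Y.-S. Lin, \emph{Open Gromov--Witten invariants on elliptic K3 surfaces and wall-crossing}, Comm. Math. Phys. 349 (2017).

\bibitem[N]{N} T. Nishinou, \emph{Disc counting on toric varieties via tropical curves}, arXiv:math/0610660.

\bibitem[S]{S} J. Solomon, \emph{Involutions, obstructions and mirror symmetry}, Adv. Math. 367 (2020).

\bibitem[T]{T} J. Tu, \emph{On the reconstruction problem in mirror symmetry}, Adv. Math. 256 (2014).

\bibitem[VW]{VW} S. Venugopalan and C. Woodward, \emph{Tropical disk potentials for almost toric manifolds}, arXiv:2604.03161.

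\bibitem[Y]{Y} H. Yuan, \emph{Family Floer program and non-archimedean SYZ mirror construction}, arXiv:2003.06106.

\end{thebibliography}

\end{document}
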